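\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\QQ}{\mathcal Q}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Zeros of Hecke cusp forms and the Planck scale]{Zeros of Hecke cusp forms in almost all balls down to the Planck scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lester, Matom\"aki and Radziwi\l\l{} proved that the zeros of a Hecke cusp form of weight $k$ for $\SL_2(\mathbb Z)$ equidistribute in hyperbolic balls whose radius is a small negative power of $\log k$. They predicted that the same holds for all radii $r\ge k^{-1/2+\varepsilon}$. We prove this prediction, unconditionally and for every Hecke cusp form, for all centers outside a set whose area tends to zero. The exponent $1/2$ is best possible.

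The proof does not use Quantum Unique Ergodicity. We show directly that a Hecke cusp form is smaller than $\exp(-k^{\varepsilon})$ only on a set of area $o(1)$, by comparing a dimension count for the Hecke relations with an expansion property of the Hecke correspondences.
\end{abstract}

\maketitle

\section{Introduction}

By the valence formula, a nonzero modular form of weight $k$ for $\SL_2(\mathbb Z)$ has $k/12$ zeros on the compactification of $X=\SL_2(\mathbb Z)\backslash\HH$. The weight says little about where they lie in the standard fundamental domain $\mathcal F$. Those of the Eisenstein series are all on the unit circle \cite{RS}, and a power of the discriminant has none in $\HH$. For Hecke cusp forms, Rudnick \cite{R} deduced from Quantum Unique Ergodicity (QUE), later proved by Holowinsky and Soundararajan \cite{HS}, that the zeros equidistribute with respect to $d\mu=dx\,dy/y^2$ as $k\to\infty$.

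Let $N_f(z,r)$ be the number of zeros of $f$, with multiplicity, in the hyperbolic ball $B(z,r)\subset\HH$. Its expected size is $\frac{k}{4\pi}\mu(B(z,r))\approx kr^2/4$. Equidistribution therefore makes sense only above the Planck scale $r=k^{-1/2}$, and one asks how close to this scale it persists.

\subsection{Zeros in almost all shrinking balls}
Lester, Matom\"aki and Radziwi\l\l{} \cite{LMR} obtained equidistribution around a fixed center for $r\ge(\log k)^{-c}$, with a small $c>0$. Wattanawanichkul \cite{W} corrected and sharpened the effective QUE behind their theorem, and reached $c=1/203$. Under the Generalized Lindel\"of Hypothesis, \cite[Theorem 1.2]{LMR} allows $r\ge k^{-1/8+\varepsilon}$, through the work of Young \cite{Y}. Without that hypothesis, \cite[Theorem 1.4]{LMR} reaches a small power of $k$ for most forms, using estimates of Luo and Sarnak \cite{LS}. The expectation stated in \cite{LMR} is that every radius $r\ge k^{-1/2+\varepsilon}$ is allowed. We prove this for almost every center.

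\begin{theorem}\label{thm:zeros}
Let $\varepsilon>0$ and let $f$ be a Hecke cusp form of weight $k\ge k_0(\varepsilon)$. Put $\gamma=(\log\log\log k)^{-1/4}$. There is a set $\mathcal E_f\subset\mathcal F$ with $\mu(\mathcal E_f)\ll\gamma$ such that
\[
\frac{N_f(z_0,r)}{k/12}=\big(1+O(\gamma)\big)\,\frac3\pi\iint_{B(z_0,r)}\frac{dx\,dy}{y^2}
\]
for all $z_0\in\mathcal F\setminus\mathcal E_f$ and all $k^{-1/2+\varepsilon}\le r\le1$. The implied constants are absolute.
\end{theorem}

No form is excluded, and one exceptional set serves for all radii. Since $N_f$ is an integer, the conclusion fails at every center when $r=k^{-1/2}$. For comparison, Humphries \cite{Hu} proved that the mass of Hecke--Maass forms equidistributes in almost every ball down to their Planck scale, assuming the Generalized Lindel\"of Hypothesis. Han and Huang \cite{HaHu} have recently constructed cusp forms, without using Hecke operators, whose zeros equidistribute for $r\ge k^{-1/4+\varepsilon}$.

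Theorem \ref{thm:zeros} falls short of the full prediction, because a prescribed center might belong to $\mathcal E_f$. We have not been able to remove this set. For a prescribed center we obtain only the modest improvement in Remark \ref{rem:every}.

\subsection{Small values of Hecke cusp forms}
It was pointed out in \cite{LMR} that the zeros equidistribute as soon as $f$ is not exponentially small, which is much less than QUE asserts. We establish a lower bound of this kind directly.

\begin{theorem}\label{thm:small}
Let $\varepsilon>0$ and let $f$ be a Hecke cusp form of weight $k\ge k_0(\varepsilon)$, scaled so that $\max_{\HH}y^{k/2}|f(z)|=1$. Then
\[
\mu\big\{z\in\mathcal F:\ y^{k/2}|f(z)|<\exp(-k^{\varepsilon})\big\}\ll(\log\log\log k)^{-3/4}.
\]
\end{theorem}

Here is the idea. Regard $f$ as a function of lattices. Its values on the sublattices of index $N$ control, through the Hecke relations, its values on those of index dividing $N$. If $f$ is negligible on a large set, these values nearly solve an overdetermined linear system. We show that the solution space of that system is very small. On the other hand, translates of $f$ by $\SL_2(\mathbb R)$ satisfy the same Hecke relations. As the translation grows, the sublattices leave the set one after another, and each new exit time yields an independent solution. So very many sublattices must leave simultaneously. We rule this out by showing that thin sets expand with almost no loss under Hecke correspondences.

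Expansion under many Hecke operators was used by Bourgain and Lindenstrauss \cite{BL} to bound mass from above. Eigenvalue estimates alone lose a factor $2$ in vertex expansion, as Kahale \cite{Ka} showed for graphs, and here such a loss would come from the Eisenstein series. We avoid it by the familiar device of imposing a cuspidal type at one prime. The few troublesome cusp forms are counted by the method of Linnik and Duke--Kowalski \cite{DK}.

The sublattices of index dividing $N$ outnumber those of index $N$ only by a factor $O(\log\log N)$. This is why the method gives a slow rate and cannot detect a single small ball.

Section \ref{sec:zeros} reduces both theorems to Theorem \ref{thm:dense}, and Section \ref{sec:small} deduces that theorem from three propositions. After some spectral estimates in Section \ref{sec:spec}, the two remaining propositions are proved in Sections \ref{sec:dim} and \ref{sec:exp}.

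\section{Zeros and small values in hyperbolic balls}\label{sec:zeros}

Throughout, $0<\varepsilon<1/10$ is fixed and $k$ is large in terms of $\varepsilon$. We scale $f$ as in Theorem \ref{thm:small} and put
\[
u(z)=\log\big(y^{k/2}|f(z)|\big)\le0,\qquad \eta=(\log\log\log k)^{-3/4}=\gamma^3 .
\]
Let $\nu=\frac3\pi\mu$ be the invariant probability measure on $X$. We identify subsets of $X$ with their preimages in $\HH$. For such a set $\mathcal A$, unfolding gives
\begin{equation}\label{eq:unfold}
\int_X\mu(\mathcal A\cap B(z,r))\,d\nu(z)=\nu(\mathcal A)\,\mu(B(i,r)).
\end{equation}
Everything rests on the following statement.

\begin{theorem}\label{thm:dense}
The points of $X$ at distance at least $1/k$ from $\{u\ge-k^{\varepsilon}\}$ form a set of $\nu$-measure at most $4\eta$.
\end{theorem}

In the disc model centered at $w\in\HH$ we have $u=\log|g(\zeta)|+\frac k2\log(1-|\zeta|^2)$ with $g$ holomorphic. As $u\le 0$, subharmonicity of $\log|g|$ gives
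\begin{equation}\label{eq:submean}
\frac1{\mu(B(w,\rho))}\int_{B(w,\rho)}|u|\,d\mu\le|u(w)|+k\log\cosh\frac\rho2\le|u(w)|+k\rho^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Suppose that $z$ is within $1/k$ of a point $w$ with $u(w)\ge-k^\varepsilon$. By \eqref{eq:submean} with $\rho=2/k$, the set $\mathcal A=\{u<-k^{2\varepsilon}\}$ occupies a proportion $O(k^{-\varepsilon})$ of $B(z,1/k)$. Theorem \ref{thm:dense} and \eqref{eq:unfold} then give $\nu(\mathcal A)\le4\eta+O(k^{-\varepsilon})$. It remains to replace $\varepsilon$ by $\varepsilon/2$.
\end{proof}

The next proposition replaces \cite[Theorem 2.1]{LMR}. A sharpening of this kind is anticipated there, with reference to unpublished work of Borichev and Sodin.

\begin{proposition}\label{prop:count}
Let $0<2\rho\le r\le1$. Suppose that every point of the circle $\partial B(z_0,r)$ is within $\rho$ of a point $w$ with $u(w)\ge-k\rho^2$. Then
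\[
N_f(z_0,r)=\frac k{4\pi}\mu(B(z_0,r))+O(kr\rho).
\]
\end{proposition}

\begin{proof}
Let $\Delta=y^2(\partial_x^2+\partial_y^2)$. As in \cite{R}, for $\varphi\in C_c^\infty(\HH)$ we have
\[
\sum_{f(\varrho)=0}\varphi(\varrho)=\frac k{4\pi}\int_\HH\varphi\,d\mu+\frac1{2\pi}\int_\HH u\,\Delta\varphi\,d\mu .
\]
Choose a radial minorant and a radial majorant of $1_{B(z_0,r)}$, with values in $[0,1]$, which agree with it outside the annulus $|\dist(z,z_0)-r|\le\rho$ and satisfy $\Delta\varphi\ll\rho^{-2}$. For both, the first term is $\frac k{4\pi}\mu(B(z_0,r))+O(kr\rho)$. The annulus is covered by $O(r/\rho)$ balls $B(w,3\rho)$ with $u(w)\ge-k\rho^2$. On each of them $\int|u|\,d\mu\ll k\rho^4$ by \eqref{eq:submean}. Hence the second term is $O(kr\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
Let $\mathcal A=\{u<-k^\varepsilon\}$, so that $\nu(\mathcal A)\ll\gamma^3$. Let $\mathcal E_f$ be the set of $z$ such that
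\[
\mu(\mathcal A\cap B(z,t))>c\gamma^2\mu(B(z,t))\quad\text{for some }t\le2,
\]
where $c>0$ is a small absolute constant. The Vitali covering lemma gives
\[
\mu(\mathcal E_f\cap B(w,1))\ll\gamma^{-2}\mu(\mathcal A\cap B(w,3))
\]
for every $w$. By \eqref{eq:unfold}, $\nu(\mathcal E_f)\ll\gamma$.

Let $z_0\notin\mathcal E_f$, let $k^{-1/2+\varepsilon}\le r\le1$, and put $\rho=\gamma r$. A ball of radius $\rho$ centered on $\partial B(z_0,r)$ fills a proportion greater than $c\gamma^2$ of $B(z_0,2r)$, so it is not contained in $\mathcal A$. Since $k\rho^2\ge k^{\varepsilon}$, Proposition \ref{prop:count} applies and gives the theorem.
\end{proof}

\begin{remark}\label{rem:every}
By \cite[Theorem 1.1]{W}, every ball of radius $\rho=(\log k)^{-2/203}$ centered in a fixed compact set carries a proportion $\gg\rho^2$ of the mass of $f$. The supremum of $y^{k/2}|f|$ is at most $k^{O(1)}$ times its $L^2$-norm \cite{X}, so each such ball contains a point with $|u|\ll\log k$. Proposition \ref{prop:count} therefore gives equidistribution around every fixed center for $r\ge(\log k)^{-1/102}$.
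\end{remark}

\section{Small values and the Hecke relations}\label{sec:small}

From now on we assume that Theorem \ref{thm:dense} fails for $f$, and we seek a contradiction.

\subsection{Lattices}
We view $X$ as the space of lattices $\Lambda\subset\mathbb C$ up to multiplication by $\mathbb C^\times$. For squarefree $N$, let $\PP_N(\Lambda)$ be the set of sublattices of index $N$. It is the product of the projective lines $\PP(\Lambda/p\Lambda)$ over $p\mid N$, and it has $\psi(N)=\prod_{p\mid N}(p+1)$ elements. If $\Lambda'\subset\Lambda$ has index prime to $N$, then $M\mapsto M\cap\Lambda'$ identifies $\PP_N(\Lambda)$ with $\PP_N(\Lambda')$. The averaging operator
\[
\TT_m\Phi(\Lambda)=\frac1{\psi(m)}\sum_{\Lambda'\in\PP_m(\Lambda)}\Phi(\Lambda')
\]
is self-adjoint on $L^2(X,\nu)$ and preserves integrals.

For $\Lambda=\mathbb Z\omega_1+\mathbb Z\omega_2$ with $\omega_1/\omega_2\in\HH$, put $F(\Lambda)=\operatorname{covol}(\Lambda)^{k/2}\omega_2^{-k}f(\omega_1/\omega_2)$. Then $|F|=e^u$. Since $f$ is a Hecke eigenform and $F$ is bounded, for squarefree $m$ we have
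\begin{equation}\label{eq:hecke}
\sum_{M\in\PP_m(\Lambda)}F(M)=c_mF(\Lambda),\qquad|c_m|\le\psi(m).
\end{equation}
Let $g_{t,\theta}$ be the real linear map of $\mathbb C$ that multiplies the line $e^{i\theta}\mathbb R$ by $e^{t/2}$ and the perpendicular line by $e^{-t/2}$. As $\theta$ varies, $g_{t,\theta}\Lambda$ runs uniformly over the hyperbolic circle of radius $t$ about $\Lambda$, projected to $X$.

\subsection{Labels}
For a nonempty compact set $S\subset X$, put $v_S(z)=\log(\cosh\dist(z,S)-1)$. The following is a hyperbolic form of Kneser's inequality for parallel sets \cite{Kn}.

\begin{lemma}\label{lem:kneser}
For every bounded interval $I\subset\mathbb R$ we have $\nu\{v_S\in I\}\le|I|$.
\end{lemma}

\begin{proof}
It suffices to show that $e^{-t}\nu\{v_S<t\}$ is nonincreasing in $t$. By monotone convergence we may take $S$ finite. Decompose $\HH$ into the Voronoi cells $C_w$ of the preimage of $S$. Each $C_w$ is star-shaped about $w$, so $\mu(C_w\cap B(w,d))/\mu(B(w,d))$ is nonincreasing in $d$. Now sum over the orbits of points $w$, dividing by the orders of their stabilizers in $\operatorname{PSL}_2(\mathbb Z)$, and use $\mu(B(w,d))=2\pi(\cosh d-1)$.
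\end{proof}

Let $G=\lfloor k^{\varepsilon/6}\rfloor$. For $0\le h\le G^4$ put $S_h=\{u\ge-hG\}$ and $v_h=v_{S_h}$, so that $v_h\ge v_{h+1}$. By the maximum principle, $e^{2\pi y}\max_x|f(x+iy)|$ is nonincreasing in $y$. Hence $S_0$ contains a point of $\mathcal F$ with $y\le k$.

Let $\mathcal H$ be the set of $z\in\mathcal F$ with $y\le k$ whose distance from $\{u\ge-k^\varepsilon\}$ is at least $1/k$. By assumption $\nu(\mathcal H)\ge4\eta-1/k$. On $\mathcal H$ we have $|v_h|\le3\log k$ for all $h$. We may therefore fix $h<G^4$ with
\[
\int_{\mathcal H}(v_h-v_{h+1})\,d\nu\le6G^{-4}\log k .
\]
For integers $|i|\le4G\log k$ define
\[
A_i=\big\{z\in X:\ \lfloor Gv_h(z)\rfloor=\lfloor Gv_{h+1}(z)\rfloor=i\big\}.
\]
We say that the points of $A_i$ have \emph{label} $i$, and that all other points have label $*$. By Lemma \ref{lem:kneser}, $\nu(A_i)\le1/G$.

If $z\in\mathcal H$ has label $*$, then either $v_h(z)-v_{h+1}(z)\ge G^{-3}$, or $v_h(z)$ is within $G^{-3}$ of one of $O(G\log k)$ multiples of $1/G$. These points have measure $O(G^{-1}\log k)$, so $\sum_i\nu(A_i)\ge3\eta$. We can thus choose $i_0$ such that
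\begin{equation}\label{eq:split}
E=\bigcup_{i>i_0}A_i\quad\text{has}\quad\nu(E)\ge\eta,\qquad\text{and}\qquad\sum_{i\le i_0}\nu(A_i)\ge\eta .
\end{equation}

\begin{lemma}\label{lem:labels}
\textup{(a)} For each lattice $M$ with an integer label $i$ there is $g\in\SL_2(\mathbb R)$ such that $|F(gM')|<e^{-G}|F(gM)|$ for all lattices $M'$ with label greater than $i$.

\textup{(b)} For $z$ outside a set of measure $k^{-25}$, the label is constant on the closed ball of radius $k^{-30}$ about $z$.
\end{lemma}

\begin{proof}
(a) Let $t=\dist(M,S_h)$ and choose $g=g_{t,\theta}$ with $gM\in S_h$. We have $v_h(M)<(i+1)/G\le v_{h+1}(M')$, so $t<\dist(M',S_{h+1})$. Therefore $gM'\notin S_{h+1}$.

(b) If the label changes in the ball, then one of $v_h,v_{h+1}$, say $v$, takes there a value $i/G$ with $|i|\le4G\log k+1$. The corresponding distance $d$ is $\gg k^{-2}$, and the derivative of $\log(\cosh d-1)$ is $\coth(d/2)\ll k^2$. So $|v(z)-i/G|\ll k^{-28}$, and Lemma \ref{lem:kneser} applies.
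\end{proof}

\subsection{Proof of Theorem \ref{thm:dense}}
Set
\[
\LL=\log k,\qquad P=\LL^{1/10},\qquad R=\exp(\LL^{1/50}),\qquad J=\lfloor\LL^{3/4}\rfloor .
\]
Let $N_0$ be the product of the primes in $(\log\log k,P]$, so that $\psi(N_0)\le e^{2P}$. Let $\QQ$ be the set of primes $q\equiv3\pmod4$ in $(R,2R]$. Call $N$ \emph{admissible of length $j$} if it is $N_0$ times a product of $j\le2J$ distinct primes of $\QQ$. In that case $\psi(N)=k^{o(1)}$.

Let $N$ be squarefree. For a sublattice $\Lambda_1\subset\Lambda$ of index dividing $N$, let $\chi_{\Lambda_1}\in\mathbb R^{\PP_N(\Lambda)}$ be the indicator vector of $\{M:M\subset\Lambda_1\}$. Define
\[
Z_N(\Lambda)=\{\chi_{\Lambda_1}:\Lambda_1\in E\}^{\perp},\qquad
\kappa(N)=\frac1{\psi(N)}\int_X\dim Z_N(\Lambda)\,d\nu .
\]
We compare $\kappa(N)$ with the size of the Hecke neighborhoods of the sets $A_i$, namely
\[
A_i(N)=\{\Lambda:\PP_N(\Lambda)\text{ meets }A_i\},\qquad
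a(N)=\frac1{\psi(N)}\sum_{i\le i_0}\nu(A_i(N)).
\]
For coprime $n,m$, the set $A_i(nm)$ is where $\TT_m1_{A_i(n)}$ is positive. Hence
\begin{equation}\label{eq:nbhd}
\nu(A_i(n))\le\nu(A_i(nm))\le\psi(m)\,\nu(A_i(n))\le\psi(nm)/G .
\end{equation}

\begin{proposition}\label{prop:triangular}
For admissible $N$ we have $a(N)\le\kappa(N)$.
\end{proposition}

\begin{proposition}\label{prop:dim}
Let $N$ be admissible of length less than $2J$. On average over the primes $q\in\QQ$ not dividing $N$,
\[
\EE_q\,\kappa(Nq)\le(1-\LL^{-3/5})\,\kappa(N)+1/k .
\]
\end{proposition}

\begin{proposition}\label{prop:exp}
There is an admissible $n$ of length less than $J$ such that, on average over the products $m$ of $J$ distinct primes of $\QQ$ not dividing $n$,
\[
\EE_m\,a(nm)\ge\LL^{-10}a(N_0).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
By \eqref{eq:split} and \eqref{eq:nbhd}, $a(N_0)\ge\eta e^{-2P}$. Take $n$ from Proposition \ref{prop:exp} and apply Proposition \ref{prop:dim} $J$ times. Together with Proposition \ref{prop:triangular} this gives
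\[
\LL^{-10}\eta\exp(-2\LL^{1/10})\le\EE_m\,a(nm)\le\EE_m\,\kappa(nm)\le\exp(-J\LL^{-3/5})+J/k .
\]
Since $J\LL^{-3/5}\sim\LL^{3/20}$, this is false for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:triangular}]
Fix $\Lambda$ and write $D=\psi(N)$. For each label $i\le i_0$ occurring in $\PP_N(\Lambda)$, choose one $M_i\in\PP_N(\Lambda)$ with that label. We claim that the vectors $\chi_{M_i}$ are linearly independent modulo $Z_N(\Lambda)^\perp$. Their number is then at most $\dim Z_N(\Lambda)$, and integrating over $\Lambda$ proves the proposition.

If the claim fails, consider the least $i$ occurring in a nontrivial relation. It gives
\[
\chi_{M_i}=\sum_{\Lambda_1}\beta_{\Lambda_1}\chi_{\Lambda_1},
\]
where all the $\Lambda_1$ have label greater than $i$. We may take the vectors on the right to be linearly independent. There are then at most $D$ of them. Their entries are $0$ or $1$, so Cramer's rule gives $|\beta_{\Lambda_1}|\le D!$. Choose $g$ for $M_i$ by Lemma \ref{lem:labels}(a), and pair the relation with the vector $(F(gM))_{M\in\PP_N(\Lambda)}$. By \eqref{eq:hecke},
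\[
|F(gM_i)|\le D^2\,D!\,e^{-G}\,|F(gM_i)| .
\]
This is impossible, since $F(gM_i)\neq0$ and $D=k^{o(1)}$.
\end{proof}

\section{Spectral estimates}\label{sec:spec}

For squarefree $N$, let $X_N$ be the space of triples $(\Lambda,M,M')$ with $M,M'\in\PP_N(\Lambda)$, up to $\mathbb C^\times$. We use the inner product
\[
\langle\Phi,\Psi\rangle=\frac1{\psi(N)}\int_X\sum_{M,M'}\Phi(\Lambda,M,M')\overline{\Psi(\Lambda,M,M')}\,d\nu .
\]
The components of $X_N$ are indexed by $d=[M:M\cap M']$, which divides $N$. The component with index $d$ is a copy of $\Gamma_0(Nd)\backslash\HH$. We write $\Phi^\natural$ for the orthogonal projection of $\Phi$ onto the functions constant on each component.

For $(m,N)=1$, the operator $\TT_m$ acts on $X_N$ through the identification of $\PP_N(\Lambda')$ with $\PP_N(\Lambda)$. It is $\sqrt m/\psi(m)$ times the usual normalized Hecke operator, whose eigenvalues we denote by $\lambda(m)$. The functions with $\Phi^\natural=0$ decompose into Maass cusp forms and Eisenstein series \cite{I}, with Laplace eigenvalues $\frac14+t^2$. For $p\nmid N$ we have $|\lambda(p)|\le2$ on the Eisenstein series, and $|\lambda(p)|\le2p^{7/64}$ on the cusp forms \cite{KS}. So for all primes $p\nmid N$ exceeding an absolute constant,
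\begin{equation}\label{eq:gap}
\|\TT_p(\Phi-\Phi^\natural)\|\le p^{-1/3}\|\Phi\| .
\end{equation}

Call a function $\Phi$ on $X_N$ \emph{tame} if $|\Phi|\le1$ and $N$ has an admissible multiple $N'$ with the following property: $\Phi(g\Lambda,gM,gM')=\Phi(\Lambda,M,M')$ whenever $g\in\SL_2(\mathbb R)$ preserves the label of every sublattice of $\Lambda$ of index dividing $N'$.

\begin{lemma}\label{lem:tame}
If $\Phi$ is tame, its spectral part with $|t|>k^{31}$ has squared norm at most $k^{-20}$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the average over circles of radius $\rho=k^{-30}$. By Lemma \ref{lem:labels}(b), $\mathcal M\Phi=\Phi$ above every $\Lambda$ outside a set of measure $k^{-25}\sum_{d\mid N'}\psi(d)\le k^{-24}$. Thus $\|\Phi-\mathcal M\Phi\|^2\le k^{-23}$. Now $\mathcal M$ acts on the spectrum by the Legendre function $P_{-1/2+it}(\cosh\rho)\ll(|t|\rho)^{-1/2}$, which is at most $1/2$ for $|t|>k^{31}$.
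\end{proof}

In the next two lemmas, $\QQ'$ is a subset of $\QQ$ with $|\QQ'|\ge|\QQ|/2$. In particular $|\QQ'|\gg R/\log R$.

\begin{lemma}\label{lem:average}
Let $s=C_0\LL^{1/2}$, with $C_0$ a large absolute constant. If $\Phi$ is tame on $X_N$ and no prime of $\QQ'$ divides $N$, then
\[
\EE_{q\in\QQ'}\,(q+1)\|\TT_q(\Phi-\Phi^\natural)\|^2\le s\|\Phi\|^2+k^{-10}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tame} it suffices to show that $\EE_q\,\lambda(q)^2\le s$ on the spectrum with $|t|\le k^{31}$. This is clear for Eisenstein series and dihedral cusp forms, where $|\lambda(q)|\le2$. Any other cusp form has a cuspidal adjoint lift $\varpi$ to $\GL_3$ \cite{GJ}, of analytic conductor $k^{O(1)}$. The Dirichlet series $-\frac{L'}{L}(\cdot,\varpi\times\tilde\varpi)$ has nonnegative coefficients. By \cite[Lemma 2.3]{ST}, its value at $1+\delta$ is at most $1/\delta+O(\log k)$ for $0<\delta\le1$. Taking $\delta=1/\log R$, we get
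\[
\sum_{q\in\QQ'}(\lambda(q)^2-1)^2\,\frac{\log q}q\ll\LL .
\]
So $\EE_q(\lambda(q)^2-1)^2\ll\LL$, and Cauchy--Schwarz completes the proof.
\end{proof}

\begin{lemma}\label{lem:few}
Let $q\in\QQ\setminus\QQ'$. Take an orthonormal basis of Maass cusp forms for $\Gamma_0(q^2)$ consisting of eigenfunctions of $\TT_p$ for all $p\neq q$. Then only $k^{o(1)}$ of its members satisfy
\[
|t|\le k^{31}\qquad\text{and}\qquad\EE_{p\in\QQ'}\,\lambda(p)^2>1+1/J .
\]
\end{lemma}

\begin{proof}
The only quadratic character ramified at no prime other than $q$ is odd, because $q\equiv3\pmod4$. The archimedean component of a Maass form with trivial central character is never isomorphic to its twist by the sign character. So none of our forms is dihedral. Their adjoint lifts $\varpi$ are cuspidal, have analytic conductor at most $k^{70}$, and satisfy $\lambda_\varpi(p)=\lambda(p)^2-1$ for $p\neq q$. The lift determines the representation up to a quadratic twist \cite[Theorem 4.1.2]{Ra}. Allowing for oldforms, each lift therefore comes from at most six basis elements.

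We use the large sieve of Thorner and Zaman \cite[Theorem 1.1]{TZ} in the following weak form. There is an absolute constant $B$ such that, for $Y\ge k^B$, $\delta>0$ and any coefficients $\beta_n$,
\begin{equation}\label{eq:sieve}
\sum_\varpi\Big|\sum_{\substack{n\le Y\\(n,\operatorname{cond}\varpi)=1}}\beta_n\lambda_\varpi(n)\Big|^2\ll_\delta Y^{1+\delta}\sum_{n\le Y}|\beta_n|^2 .
\end{equation}
Here $\varpi$ runs over the cuspidal representations of $\GL_3$ with trivial central character and analytic conductor at most $k^{70}$.

Let $\mathcal N$ be the number of forms to be counted, and let $Q=|\QQ'|$. Let $l$ be the least integer with $R^l\ge k^B$, so that $l\ll\LL^{49/50}$. Distribute the primes of $\QQ'$ independently and uniformly among $l$ classes. For a form being counted, the sum of $\lambda_\varpi(p)$ over one class has mean at least $Q/(lJ)$. Its variance is at most $QR^{1/2}/l$, since $|\lambda_\varpi(p)|\le R^{1/4}$. By Chebyshev's inequality, all $l$ sums are at least $Q/(2lJ)$, except with probability at most $4l^2J^2R^{1/2}/Q=o(1)$. Fix a partition for which this holds for at least $\mathcal N/2$ forms.

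The product of the $l$ sums is a sum of $\lambda_\varpi(n)$ over at most $(Q/l)^l$ distinct integers $n\le Y=(2R)^l=k^{B+o(1)}$. Hence \eqref{eq:sieve} gives
\[
\mathcal N\ll_\delta Y^\delta\big(8RlJ^2/Q\big)^l\le Y^\delta\LL^{3l}=k^{B\delta+o(1)} .
\]
As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\section{The dimension of the solution space}\label{sec:dim}

\subsection{Adding one prime}
A function on $X_N$ assigns to each $\Lambda$ a matrix indexed by $\PP_N(\Lambda)$. Put $\tau(\Phi)=\psi(N)^{-1}\int_X\tr\Phi\,d\nu$. Then $\langle\Phi,\Psi\rangle=\tau(\Phi\Psi)$ when the matrices are real and symmetric. Let $\Pi(\Lambda)$ be the orthogonal projection onto $Z_N(\Lambda)$, so that $\tau(\Pi)=\|\Pi\|^2=\kappa(N)$.

\begin{lemma}\label{lem:step}
Let $N$ be squarefree with all prime factors greater than $\log\log k$. Let $q\nmid N$ be prime, and write $\kappa=\kappa(N)$. Then $\kappa(Nq)\le\kappa$. If
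\[
\|\TT_q(\Pi-\Pi^\natural)\|^2\le\delta\kappa\qquad\text{with}\qquad0<\delta\le\eta^2/8,
\]
then
\begin{equation}\label{eq:step1}
\kappa(Nq)\le\Big(1-\frac{\eta}{2(q+1)}\Big)\kappa .
\end{equation}
If in addition $0<\kappa\le\eta^{20}$, then
\begin{equation}\label{eq:step2}
\kappa(Nq)\le\Big(1-\frac{\min(\kappa^{-1/10},\,\eta^2/(4\delta))}{2(q+1)}\Big)\kappa .
\end{equation}
\end{lemma}

\begin{proof}
The set $\PP_{Nq}(\Lambda)$ is the disjoint union of the sets $\PP_N(\Lambda')$ over $\Lambda'\in\PP_q(\Lambda)$, and each of these is identified with $\PP_N(\Lambda)$. Separating the $\Lambda_1\in E$ according to whether $q$ divides their index, we find
\[
Z_{Nq}(\Lambda)=\Big\{(\xi_{\Lambda'})\in\bigoplus_{\Lambda'}Z_N(\Lambda'):\ \sum_{\Lambda'}\xi_{\Lambda'}\in Z_N(\Lambda)\Big\}.
\]
Let $\Sigma(\Lambda)$ be the orthogonal projection onto $\sum_{\Lambda'}Z_N(\Lambda')$, and put $\sigma=\tau(\Sigma)\ge\kappa$. The last condition has rank at least $\tr\Sigma(\Lambda)-\dim Z_N(\Lambda)$. Therefore
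\begin{equation}\label{eq:rec}
\kappa(Nq)\le\kappa-\frac{\sigma-\kappa}{q+1}\le\kappa .
\end{equation}

We now bound $\sigma$ from below. Write $V=\Sigma^\natural$. The matrix $V$ is obtained by writing $\Sigma(\Lambda)$ in each oriented basis of $\Lambda$ modulo $N$, and averaging over these bases and over $\Lambda$. So $0\le V\le I$. Its entry at $(M,M')$ is a number $V_d$ depending only on $d=[M:M\cap M']$, and $V_1=\sigma$. Since $\Sigma\cdot\TT_q\Pi=\TT_q\Pi$, we have
\begin{equation}\label{eq:kappa}
\kappa=\langle\Sigma,\TT_q\Pi\rangle\le\langle\Sigma,\Pi^\natural\rangle+\sqrt{\delta\kappa\sigma}=\tau(V\Pi)+\sqrt{\delta\kappa\sigma}.
\end{equation}
Let $\phi=1_E-\nu(E)$, and use the same letter for the diagonal matrix with entries $\phi(M)$. The vectors of $Z_N(\Lambda)$ vanish at every $M\in E$. Hence
\begin{equation}\label{eq:dominate}
\Pi\le(1-\nu(E))I-\phi\le(1-\eta)I-\phi .
\end{equation}
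As $\tau(V\phi)=0$, this gives $\tau(V\Pi)\le(1-\eta)\sigma$. By \eqref{eq:kappa}, $\kappa\le(1-\eta/2)\sigma$. Now \eqref{eq:step1} follows from \eqref{eq:rec}.

For \eqref{eq:step2}, let $\Pi'$ be the orthogonal projection onto the range of $V^{1/2}\Pi$, so that $\tau(\Pi')\le\kappa$. By \eqref{eq:dominate} and Cauchy--Schwarz,
\begin{equation}\label{eq:second}
\tau(V\Pi)=\tau(\Pi'V^{1/2}\Pi V^{1/2})\le(1-\eta)\kappa+\sqrt\kappa\,\|V^{1/2}\phi V^{1/2}\| .
\end{equation}
Given $M$, there are $d$ lattices $M'\in\PP_N(\Lambda)$ with $[M:M\cap M']=d$. The mean of $\phi(M)\phi(M')$ over the corresponding component of $X_N$ is $\langle U_d\phi,\phi\rangle$, where $U_d$ is the operator on $L^2(X,\nu)$ given by
\[
U_d=\prod_{p\mid d}\frac{(p+1)\TT_p^2-1}{p}.
\]
By \eqref{eq:gap}, $|\langle U_d\phi,\phi\rangle|\le d^{-1/2}$. Also $|V_d|\le\sigma$ and $\sum_ddV_d^2=\tau(V^2)\le\sigma$. Splitting the sum at $d=\sigma^{-1/2}$, we obtain
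\[
\|V^{1/2}\phi V^{1/2}\|^2=\tau(\phi V\phi V)=\sum_{d\mid N}dV_d^2\,\langle U_d\phi,\phi\rangle\le2\sigma^{5/4}.
\]
With \eqref{eq:kappa} and \eqref{eq:second}, this yields $\eta\sqrt\kappa\le\sqrt2\,\sigma^{5/8}+\sqrt{\delta\sigma}$. So for $\kappa\le\eta^{20}$,
\[
\sigma\ge\min\Big(\Big(\frac{\eta^2\kappa}8\Big)^{4/5},\frac{\eta^2\kappa}{4\delta}\Big)\ge\kappa\min\Big(\kappa^{-1/10},\frac{\eta^2}{4\delta}\Big)\ge2\kappa .
\]
Thus $\sigma-\kappa\ge\sigma/2$, and \eqref{eq:rec} gives \eqref{eq:step2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dim}}
We first show that
\begin{equation}\label{eq:N0}
\kappa(N_0)\le\exp(-P^{1/4}).
\end{equation}
Start from $N=1$ and adjoin the prime factors $q$ of $N_0$ in increasing order. By \eqref{eq:gap} we may use $\delta=q^{-2/3}$ at each step. We may assume that $\kappa$ stays positive.

The primes in $(\log\log k,\sqrt P]$ have reciprocal sum $(1+o(1))\log\log\log k$. After these, \eqref{eq:step1} gives
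\[
\kappa\le\exp\big(-\tfrac13(\log\log\log k)^{1/4}\big)\le\eta^{20}.
\]
For $q>\sqrt P$ we have $\eta^2/(4\delta)\ge P^{3/10}$. As long as $\kappa\ge P^{-3}$, it follows from \eqref{eq:step2} and concavity that each step lowers $\kappa^{1/10}$ by at least $1/(20(q+1))$. The primes in $(\sqrt P,P/2]$ have reciprocal sum $\log2+o(1)$, while $\kappa^{1/10}\le\eta^2=o(1)$. So $\kappa<P^{-3}$ after these primes. Each prime in $(P/2,P]$ then multiplies $\kappa$ by at most $1-P^{3/10}/(2(P+1))$. This proves \eqref{eq:N0}.

Now let $N$ be admissible. If $\kappa(N)\le1/k$, the proposition follows from $\kappa(Nq)\le\kappa(N)$. Otherwise we apply Lemma \ref{lem:average} to the tame function $\Pi$. It shows that for at least half of the primes $q$ we may take $\delta=4s/(q+1)$ in Lemma \ref{lem:step}. By \eqref{eq:N0},
\[
\kappa(N)^{-1/10}\ge\exp(\LL^{1/40}/10)>2R>\eta^2/(4\delta).
\]
So for these primes \eqref{eq:step2} gives $\kappa(Nq)\le(1-\eta^2/(32s))\kappa(N)$. For the others, $\kappa(Nq)\le\kappa(N)$. Since $\eta^2/(64s)\ge\LL^{-3/5}$, the proof is complete. \qed

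\section{Expansion under Hecke correspondences}\label{sec:exp}

\subsection{A cuspidal projection}
For $q\in\QQ$, let $X_q^*\cong\Gamma_0(q^2)\backslash\HH$ be the component of $X_q$ on which $M\neq M'$. Its fiber above $\Lambda$ is the set of ordered pairs of distinct points of $\PP(\Lambda/q\Lambda)$. The group $\PGL_2(\mathbb F_q)$ acts on this set. Let $\mathcal C$ be the operator that, in each fiber, projects orthogonally onto the sum of the cuspidal isotypic components.

\begin{lemma}\label{lem:cusp}
The operator $\mathcal C$ commutes with the Laplacian and with $\TT_m$ for $q\nmid m$. Its image lies in the cuspidal spectrum. In each fiber, its matrix has diagonal entries at least $1/3$, and its other entries are at most $3/q$ in absolute value.
\end{lemma}

\begin{proof}
The identifications of fibers made by $\SL_2(\mathbb R)$ and by $\TT_m$ come from linear isomorphisms modulo $q$. This gives the first claim. A cuspidal representation has no nonzero vector fixed by a unipotent subgroup of order $q$. So a function in the image of $\mathcal C$ sums to zero over each orbit of such a subgroup, and all its constant terms vanish.

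There are $(q-1)/2$ cuspidal characters, each of degree $q-1$; see \cite[\S5.2]{FH}. Their sum $\Theta$ equals $(q-1)^2/2$ at the identity and $-(q-1)/2$ at the other unipotent elements. It is $0$ at the nontrivial split elements, and $0$ or $2$ at the elliptic ones. The entry of $\mathcal C$ at two pairs $\xi,\xi'$ is
\[
\frac1{q(q+1)}\sum_{g\xi=\xi'}\Theta(g),
\]
a sum over a coset of a split torus. For $\xi=\xi'$ it equals $(q-1)^2/(2q(q+1))$. Otherwise the coset has $q-1$ elements and does not contain the identity. At most two of its elements are unipotent, since $\tr^2=4\det$ is a nontrivial equation of degree at most two on the coset. This gives the bound $3/q$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exp}}
Let $q_1,\dots,q_J$ be random distinct primes of $\QQ$, and put $a_j=\EE\,a(N_0q_1\cdots q_j)$. If $a_J\ge a_0/2$, we take $n=N_0$. Otherwise $a_j-a_{j+1}\ge wa_0$ for some $j<J$, where $w=1/(2J)$. There is then an admissible $n$ of length $j$ with
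\begin{equation}\label{eq:loss}
a(n)-\EE_q\,a(nq)\ge wa_0\ge wa(n),
\end{equation}
where the last inequality comes from \eqref{eq:nbhd}. We show that this $n$ has the required property. The loss in \eqref{eq:loss} supplies many pairs of lattices with a common neighbor, and such pairs expand well because of Lemma \ref{lem:cusp}.

Below, all sums over $i$ are over $i\le i_0$. Write
\[
B_i=A_i(n),\qquad b=\sum_i\nu(B_i)=\psi(n)a(n)\ge\eta .
\]
Choose at random $J$ distinct primes of $\QQ$ not dividing $n$. Let $q$ be the first of them, and let $m$ be the product of the other $J-1$. We must bound $\EE\,a(nmq)$ from below.

\emph{Step 1: pairs.} Let $e_i(\Lambda)$ be the number of $M\in\PP_q(\Lambda)$ lying in $B_i$. On $X_q^*$ define $\Phi_i(\Lambda,M,M')=1/e_i(\Lambda)$ if $M,M'\in B_i$, and $\Phi_i=0$ otherwise. Extended by zero to $X_q$, this function is tame. Its sum over a fiber is $\max(e_i-1,0)$. Hence
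\begin{equation}\label{eq:mass}
\|\Phi_i\|^2\le\langle\Phi_i,1\rangle\le\nu(B_i),\qquad
\EE\sum_i\langle\Phi_i,1\rangle=\psi(n)\big(a(n)-\EE_q\,a(nq)\big)\ge wb .
\end{equation}
Put $\Psi_i=\TT_m\Phi_i$ and $\alpha_i=\TT_m1_{B_i}$. The function $\Psi_i$ is nonnegative and symmetric in $M,M'$, and it has the same integral as $\Phi_i$. Since $\sum_{M'}\Phi_i(\Lambda,M,M')\le1_{B_i}(M)$, we also have
\begin{equation}\label{eq:marginal}
\sum_{M'}\Psi_i(\Lambda,M,M')\le\alpha_i(M).
\end{equation}

\emph{Step 2: much of $\Psi_i$ lies on a few points of each fiber.} Let $K=(12s/w)^2$. Given $i$ and $\Lambda$, call $M\in\PP_q(\Lambda)$ \emph{heavy} if
\[
\alpha_i(M)>\frac1K\sum_{M''\in\PP_q(\Lambda)}\alpha_i(M''),
\]
and \emph{light} otherwise. Let $H_i\subset X_q^*$ be the set where $M$ and $M'$ are both heavy. It has at most $K^2$ points in each fiber, and none unless $\Lambda\in A_i(nmq)$. So
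\begin{equation}\label{eq:H}
\sum_i\|1_{H_i}\|^2\le K^2\psi(nm)\,a(nmq).
\end{equation}

The light lattices satisfy $\sum_{M\text{ light}}\alpha_i(M)\le K^{-1/2}\big(\sum_M\sqrt{\alpha_i(M)}\big)^2$. By \eqref{eq:marginal},
\[
\langle\Psi_i,1-1_{H_i}\rangle\le2K^{-1/2}(q+1)\|\TT_q\sqrt{\alpha_i}\|^2 .
\]
The function $\sqrt{\alpha_i}$ is tame on $X$ and has squared norm $\nu(B_i)$. By Cauchy--Schwarz and \eqref{eq:nbhd}, the square of its mean is at most $\nu(B_i)\psi(nm)/G\le\nu(B_i)/(3R)$. Applying Lemma \ref{lem:average} with $m$ fixed, we find
\[
\EE\sum_i(q+1)\|\TT_q\sqrt{\alpha_i}\|^2\le b+sb+k^{-9}\le3sb .
\]
With \eqref{eq:mass} this gives $\EE\sum_i\langle\Psi_i,1_{H_i}\rangle\ge wb/2$. The bounds for the entries of $\mathcal C$ in Lemma \ref{lem:cusp} now yield
\begin{equation}\label{eq:lower}
\EE\sum_i\langle\mathcal C\Psi_i,1_{H_i}\rangle\ge\frac{wb}6-\frac{3K^2b}R\ge\frac{wb}7 .
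\end{equation}

\emph{Step 3: $\mathcal C\Psi_i$ has small norm.} We claim that for each fixed $q$,
\begin{equation}\label{eq:upper}
\EE_m\,\psi(m)\sum_i\|\mathcal C\Psi_i\|^2\le4b .
\end{equation}
Let $\QQ'$ be the set of primes of $\QQ$ not dividing $nq$. Let $\varphi$ run over the basis in Lemma \ref{lem:few}, normalized for our inner product. By Lemma \ref{lem:cusp}, the left side of \eqref{eq:upper} equals
\[
\sum_\varphi\EE_m\Big(\frac{m\lambda_\varphi(m)^2}{\psi(m)}\Big)\sum_i|\langle\mathcal C\Phi_i,\varphi\rangle|^2 .
\]
If $\EE_{p\in\QQ'}\lambda_\varphi(p)^2\le1+1/J$, Maclaurin's inequality gives $\EE_m\lambda_\varphi(m)^2\le(1+1/J)^{J-1}<3$. By \eqref{eq:mass}, these forms contribute at most $3b$.

For the other forms we use the trivial bound $m\lambda_\varphi(m)^2/\psi(m)\le\psi(m)=k^{o(1)}$. Those with $|t|>k^{31}$ contribute $O(k^{-18})$ by Lemma \ref{lem:tame}, since $\mathcal C$ commutes with the Laplacian and there are fewer than $k$ labels. By Lemma \ref{lem:few}, only $k^{o(1)}$ forms remain. The sets $A_i$ are disjoint, so at each point at most $\psi(nq)$ of the functions $\Phi_i$ are nonzero. For each remaining form, Cauchy--Schwarz therefore gives
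\[
\sum_i|\langle\Phi_i,\mathcal C\varphi\rangle|^2\le\psi(nq)\max_i\|\Phi_i\|^2\le\frac{\psi(nq)\psi(n)}G .
\]
Their total contribution is $k^{o(1)}/G=o(b)$, which proves \eqref{eq:upper}.

Finally, we apply Cauchy--Schwarz to \eqref{eq:lower} and insert \eqref{eq:H} and \eqref{eq:upper}. This gives
\[
(wb/7)^2\le4b\cdot K^2\psi(n)\,\EE\,a(nmq).
\]
Since $b=\psi(n)a(n)$, and $a(n)\ge wa_0$ by \eqref{eq:loss}, we conclude that
\[
\EE\,a(nmq)\ge\frac{w^3}{196K^2}\,a_0\gg\frac{a_0}{J^7s^4}\gg\LL^{-8}a(N_0).
\]
This proves Proposition \ref{prop:exp}. \qed

\end{document}
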